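\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}\newcommand{\RU}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CO}{\mathcal O}\newcommand{\CR}{\mathcal R}\newcommand{\CV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}\newcommand{\fc}{\mathfrak c}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}\newcommand{\bd}{\mathbf d}\newcommand{\half}{\tfrac12}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Fourier Coefficients and Generic Summands]
{Fourier Coefficients of Cusp Forms on Unitary Groups and the Generic Summand Conjecture}
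\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The twisted automorphic descent of Jiang and Zhang starts from the largest non-zero Bessel-Fourier coefficient of a cuspidal representation and from a conjecture on its spectrum. We locate this coefficient for cuspidal representations $\pi$ of unitary groups, of any rank and signature, that have a generic Arthur parameter, are discrete series at the real places, and are generic at the finite places. The first occurrence index depends only on $\pi_\infty$, and the Generic Summand Conjecture holds for $\pi$. Over $\Q$, if $\pi_\infty$ is not generic, the global wavefront set of $\pi$ is the complex wavefront set of $\pi_\infty$. These results hold over real abelian fields whenever the infinitesimal character avoids finitely many hyperplanes. In general they assume Leopoldt's conjecture and the irreducibility of the attached Galois representations. The proof goes through a simultaneous non-vanishing theorem for central $L$-values, which is obtained from Selmer groups.
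\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real number field with adele ring $\A$, let $E$ be a totally imaginary quadratic extension of $F$, and let $G=\RU(V)$ be the unitary group of an $n$-dimensional Hermitian space over $E$. The endoscopic classification (\cite{Mok}, \cite{KMSW}), which we use throughout, attaches a global Arthur parameter to each cuspidal automorphic representation $\pi$ of $G(\A)$. We consider generic parameters, that is, isobaric sums
$$\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_r$$
of distinct conjugate self-dual cuspidal representations of general linear groups over $E$. The classification does not say which Fourier coefficients of $\pi$ are non-zero.

That information is the input to the construction of cuspidal modules by D. Jiang and L. Zhang (\cite{JZ}). They consider the Bessel modules of $\pi$, which are attached to the partitions $[(2\ell+1)1^{n-2\ell-1}]$, and the {\sl first occurrence index} $\ell_0(\pi)$, the largest $\ell$ for which such a module is non-zero. Their {\sl Generic Summand Conjecture} (\cite[Conjecture 2.3]{JZ}) predicts that some Bessel module of index $\ell_0(\pi)$ pairs non-trivially with a cuspidal representation whose parameter is generic. They verify it when the maximal nilpotent orbit of $\pi$ is regular or subregular. Behind the conjecture lies the problem of finding $\ell_0(\pi)$ and, more generally, the set $\fp^m(\pi)$ of maximal partitions that support a Fourier coefficient of $\pi$.

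The local version of this problem has been studied by means of root numbers in \cite{JLZ} and \cite{JLLMZ}. Globally, the Gan-Gross-Prasad conjecture for unitary groups is now a theorem (\cite{BPC}, \cite{BLX}). It converts the problem into the non-vanishing of $L(\half,\Pi\times\Sigma)$ for some $\Sigma$ with prescribed local behavior, whose degree may be much smaller than $n$. In \cite{JZ2}, Jiang and Zhang argue in the opposite direction, from Fourier coefficients to $L$-values, and obtain non-vanishing character twists for $n\le4$. Here we prove the required non-vanishing first and deduce the Fourier coefficients from it.

\subsection{Main results}
A discrete series representation $\pi_v$ of $\RU(p,q)$ is given by its Harish-Chandra parameter $a_1>\cdots>a_n$ and a sequence of signs $s=(s_1,\dots,s_n)$, which records whether $a_i$ belongs to $\RU(p)$ or to $\RU(q)$. A {\sl block} of $s$ is a maximal string of consecutive equal signs. Let $b(s)$ be the number of blocks, and let $s^\flat$ be obtained by deleting one sign from each block. Define the partition
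$$\lambda(\pi_v)=[\,b(s),\,b(s^\flat),\,b(s^{\flat\flat}),\dots],$$
and write $\lambda_1(\pi_v)=b(s)$. For example, $(+,+,-,+,-,-)$ gives $[4,2]$. This partition describes the complex wavefront set of $\pi_v$ (Lemma \ref{upper}).

We use two hypotheses, both of which are expected always to hold.
\begin{itemize}
\item[(L)] Leopoldt's conjecture holds for the compositum of $F$ with any real abelian extension of $\Q$.
\item[(I)] The $p$-adic Galois representations attached to each $\Pi_i$ are irreducible for all $p$ in a set of Dirichlet density one.
\end{itemize}
Hypothesis (L) is a theorem of Brumer when $F/\Q$ is abelian (\cite{Br}). A general proof of Leopoldt's conjecture has been announced by OpenAI, as reported in arXiv:2612.29355; we do not rely on it. Hypothesis (I) is a theorem if, at one real place, different subsets of $\{a_1,\dots,a_n\}$ of the same size have different sums (\cite[Theorem 5.5.2]{BLGGT}). It also holds for any $\Pi_i$ that is square-integrable at a finite place (\cite{TY}).

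\begin{thm}[First Occurrence and Generic Summands]\label{main1}
Let $\pi$ be a cuspidal automorphic representation of $G(\A)$ with a generic parameter. Suppose that $\pi_v$ is a discrete series at each real place and is generic at each finite place. Assume {\rm (L)} and {\rm (I)}. Then
$$\ell_0(\pi)=\min_{v\mid\infty}\Big\lfloor\frac{\lambda_1(\pi_v)-1}2\Big\rfloor .$$
For every $0\le\ell\le\ell_0(\pi)$, some Bessel module of $\pi$ of index $\ell$ pairs non-trivially with a cuspidal representation $\sigma$ with a generic parameter. In particular, the Generic Summand Conjecture holds for $\pi$. If $2\ell+1<n$, the parameter of $\sigma$ can be taken to be automorphically induced from one Hecke character.
\end{thm}

\begin{thm}[Global Wavefront Set]\label{main2}
In the situation of Theorem \ref{main1}, suppose that $\lambda(\pi_v)$ is the same partition $\lambda\neq[n]$ at all real places. Then $\fp^m(\pi)=\{\lambda\}$.
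\end{thm}

For $F=\Q$ there is only one real place. The excluded case $\lambda=[n]$ concerns Whittaker coefficients, which are governed by \cite{GRS11}. Genericity of $\pi_v$ is automatic when $v$ splits in $E$ or $\pi_v$ is unramified. By the proof of \cite[Theorem 7.1]{JZ}, Theorem \ref{main1} realizes $\pi$ as a twisted automorphic descent at its first occurrence, with an auxiliary parameter built from a Hecke character.

We do not prove the Generic Summand Conjecture in full. The method does not reach orthogonal groups, archimedean components outside the discrete series, or general non-generic finite components.

Both theorems rest on the following one. Call a Hecke character of $E$ {\sl elementary} if it has finite order, is trivial on $\A^\times$ and at every non-split place of $F$, and ramifies only at places of local degree one over $\Q$.

\begin{thm}[Simultaneous Non-vanishing]\label{main3}
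Let $\Pi_1,\dots,\Pi_r$ be conjugate symplectic cuspidal representations whose isobaric sum is regular in the sense of Section \ref{packets}. Assume {\rm (L)} and {\rm (I)}, and suppose that $\epsilon(\half,\Pi_i)=1$ for all $i$. Then there is an elementary character $\chi$ with $L(\half,\Pi_i\otimes\chi)\ne0$ for all $i$.
\end{thm}

\subsection{Main ideas and their sources}
A central zero makes a certain holomorphic theta lift cuspidal. Deforming this cusp form $p$-adically produces a non-zero Selmer class. The passage from central zeros to Selmer classes is due to Skinner and Urban (\cite{SU}) and to Bella\"iche and Chenevier (\cite{BC09}). Hernandez (\cite{He}) used non-tempered holomorphic cusp forms for this purpose when $n=1$. We need arbitrary weights over a CM field, so we give a full proof.

We then make the Selmer groups vanish by twisting, following the method of Mazur and Rubin (\cite{MR07}, \cite{MR18}). This requires their dimensions to be even. We obtain the parity by a pigeonhole argument among quadratic twists, without using the parity conjecture.

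Finally, Theorem \ref{main3} over a cyclic extension of $F$ provides parameters $\Sigma$ whose local root numbers single out the given $\pi$ in its packet. The resulting $\sigma$ is again of a type to which the argument applies. Iterating gives a global version of the consecutive local descents of \cite{JLZ}.

\subsection{Structure of this paper}
Section \ref{prelim} collects the facts we need on Fourier coefficients, packets and periods. Section \ref{zeros} constructs Selmer classes from central zeros, and Section \ref{nonvan} proves Theorem \ref{main3}. Section \ref{periods} constructs non-zero periods, and Section \ref{final} proves Theorems \ref{main1} and \ref{main2}. An exchange of roots needed for the iteration is carried out in Appendix \ref{app}.

\section{Generic Parameters and Fourier Coefficients}\label{prelim}

We write $c$ for the conjugation of $E/F$, $\omega_{E/F}$ for its quadratic character, and $[H]=H(F)\backslash H(\A)$. The non-split places of $F$ include the real ones. Fix a unitary Hecke character $\mu_1$ of $E$ extending $\omega_{E/F}$.

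\subsection{Fourier coefficients and partitions}
Let $(e,h,f)$ be an $F$-rational $\mathfrak{sl}_2$-triple in $\fg=\fu(V)$. The element $h$ grades $\fg$; put $N_{\ge j}=\exp\fg_{\ge j}$. Through the trace form and an additive character of $F\backslash\A$, the element $f$ defines a character $\psi_f$ of $[N_{\ge2}]$. The Jordan type of $f$ belongs to $\fp(\pi)$ if, for some such triple, integration over $[N_{\ge2}]$ against $\psi_f^{-1}$ is non-zero on $\pi$. The maximal elements of $\fp(\pi)$ for the dominance order form $\fp^m(\pi)$.

Suppose that $f$ has type $[k\,1^m]$, and write $V=V_k\oplus W$ accordingly. For $\varphi\in\pi$ consider the function
\begin{equation}\label{coef}
g\longmapsto\int_{[N_{\ge1}]}\varphi(ug)\,\Theta(ug)\,du,\qquad g\in\RU(W)(\A).
\end{equation}
For odd $k$ we take $\Theta(ug)=\psi_f^{-1}(u)$, and this is a Bessel coefficient. For even $k$ we take for $\Theta$ a theta function attached to $\psi_f^{-1}$ and $\mu_1^{-1}$, and this is a Fourier-Jacobi coefficient. These functions are bounded because $\varphi$ is cuspidal. If one of them has non-zero integral against a form in a cuspidal representation $\sigma$ of $\RU(W)(\A)$, we say that $(\pi,\sigma)$ has a {\sl non-zero period of type $[k\,1^m]$}.

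\begin{lem}\label{upper}
If $v$ is real and $\pi_v$ is a discrete series, then $\lambda(\pi_v)$ dominates every element of $\fp(\pi)$.
\end{lem}
\begin{proof}
A non-zero Fourier coefficient gives a non-zero $(\fg_{\ge2},\psi_f)$-equivariant functional on the Harish-Chandra module of $\pi_v$. By \cite{Ma}, $f$ lies in the associated variety of the annihilator of $\pi_v$. This variety is the closure of one orbit, whose partition is the shape of the following tableau (\cite{Ya}, \cite{Tr}). Read $s$ from left to right. Append each sign to the highest row in which the signs will still alternate, and start a new row if there is none. A sign enters the first row exactly when it begins a block, and the other rows are built from $s^\flat$ by the same rule. The shape is therefore $\lambda(\pi_v)$.
\end{proof}

\subsection{Packets and their labels}\label{packets}
An isobaric sum $\Pi$ of conjugate self-dual cuspidal representations is {\sl regular} if its parameter at each complex embedding is $\bigoplus_i(z/\bar z)^{a_i}$, with distinct {\sl weights} $a_i$ that all lie in $\Z$ or all lie in $\half+\Z$. The summands are conjugate orthogonal (sign $+1$) in the first case and conjugate symplectic (sign $-1$) in the second (\cite{Mok}). They are everywhere tempered (\cite{Ca}). We identify $\Pi_v$ with its Langlands parameter.

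Let $\pi$ have a regular parameter $\Pi$, necessarily of sign $(-1)^{n-1}$. At a non-split place $v$, call an irreducible summand of $\Pi_v$ {\sl relevant} if it is conjugate self-dual of the same sign as $\Pi$. The pair $(V_v,\pi_v)$ is determined by $\Pi_v$ and a {\sl label} $\eta_{\pi_v}$, which assigns $\pm1$ to each relevant summand. We normalize labels by a global Whittaker datum. We extend them multiplicatively, with value $1$ on each $\beta\oplus\beta^{c\vee}$. Put $\bd(\alpha)=(-1)^{\dim\alpha}$. We use the following standard facts (\cite{Mok}, \cite{KMSW}, \cite{GGP}, \cite{GRS11}).
\begin{itemize}
\item[(C1)] A member of the global packet occurs in the discrete spectrum if and only if $\prod_v\eta_{\pi_v}(\Pi_{i,v})=1$ for all $i$. It then occurs once.
\item[(C2)] Multiplying the Hermitian form by $t\in F^\times$ multiplies the label by $\bd$ at the places where $\omega_{E/F,v}(t)=-1$, and preserves it elsewhere.
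\item[(C3)] $\pi_v$ is generic if and only if $\eta_{\pi_v}\in\{1,\bd\}$. The member whose labels are all trivial is globally generic.
\item[(C4)] At a real place, $\eta_{\pi_v}((z/\bar z)^{a_i})=\pm(-1)^is_i$, with a sign independent of $i$.
\end{itemize}

\begin{lem}\label{scale}
Let $\pi$ and $\pi'$ be cuspidal on $\RU(V)$ and $\RU(V')$, both with parameter $\Pi$. Suppose that $\eta_{\pi'_v}=\eta_{\pi_v}\bd^{e_v}$ at all non-split $v$, with almost all $e_v$ zero. Assume that $\sum e_v$ is even, or that some $\Pi_i$ has odd degree, or that $\Pi_v$ has no relevant summand at some non-split place. Then $V'\cong tV$ for some $t\in F^\times$, and this identifies $\pi'$ with $\pi$.
\end{lem}
\begin{proof}
In the second case $\sum e_v$ is even by (C1). In the third case we can make it even by changing one $e_v$. Choose $t$ with $\omega_{E/F,v}(t)=(-1)^{e_v}$, and apply (C2), the Hasse principle and multiplicity one.
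\end{proof}

\subsection{The Gan-Gross-Prasad theorems}
Fix a non-trivial character $\psi$ of $\A_E/(E+\A)$, and put $\epsilon(\alpha)=\epsilon(\half,\alpha,\psi_v)$. This is $\pm1$ if $\alpha$ is conjugate symplectic, and it is $1$ if $\alpha=\beta\oplus\beta^{c\vee}$ (\cite[Section 5]{GGP}). Likewise, split places contribute $1$ to a global conjugate symplectic root number. At a real place, $\epsilon((z/\bar z)^a)=\pm\operatorname{sgn}(a)$ for $a\in\half+\Z$, with a sign depending only on $\psi_v$.

The next statement combines the global theorems (\cite{BPC}, \cite[Theorem 1.1]{BLX}) with the local ones (\cite{Be}, \cite{GI}, \cite{Xue}). By (C2), a change of $\psi$ or of the Whittaker datum is absorbed by rescaling the form.

\begin{thm}\label{ggp}
Let $n=k+m$ with $k,m\ge1$. Let $\Pi$ and $\Sigma$ be regular, of degrees $n$ and $m$ and of signs $(-1)^{n-1}$ and $(-1)^n$. Suppose that $L(\half,\Pi\times\Sigma)\ne0$. Then there are Hermitian spaces $W\subset V'$ and cuspidal representations $\pi'$ of $\RU(V')(\A)$ and $\sigma$ of $\RU(W)(\A)$ with a non-zero period of type $[k\,1^m]$. The parameter of $\pi'$ is $\Pi$. That of $\sigma$ is $\Sigma$ for odd $k$ and $\Sigma\otimes\mu_1$ for even $k$. At each non-split place,
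$$\eta_{\pi'_v}(\alpha)=\epsilon(\alpha\otimes\Sigma_v),$$
and $\eta_{\sigma_v}$, viewed as a function of the relevant summands $\beta$ of $\Sigma_v$, equals $\epsilon(\Pi_v\otimes\beta)$ up to a power of $\bd$.
\end{thm}

We shall also use the following existence statement for characters.

\begin{lem}\label{glob}
Prescribe a character of $E_v^\times/F_v^\times$ at finitely many non-split places, including all real ones, and a character of its maximal compact subgroup at finitely many split places. There is a character of $\A_E^\times/E^\times\A^\times$ with these restrictions that is unramified elsewhere, except at one split place of degree one.
\end{lem}
\begin{proof}
Identify this group with $[\RU(1)]$. The product of the maximal compact subgroups meets $\RU(1)(F)$ in a finite group. Shrinking one auxiliary factor makes the intersection trivial, and every character of the resulting compact group extends.
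\end{proof}

\subsection{Galois representations}
Fix a prime $p$ and an isomorphism $\mathbb C\cong\overline\Q_p$. Uniformizers correspond to geometric Frobenius elements, and the cyclotomic character $\cyc$ has Hodge-Tate weight $-1$. To a regular conjugate symplectic $\Pi$ one attaches a semisimple de Rham representation $\rho_\Pi$ of $G_E=\Gal(\overline E/E)$, with $\rho_\Pi^c\cong\rho_\Pi^\vee(1)$. Its Hodge-Tate weights are $-a_i-\half$. At every finite place $w$, its Frobenius-semisimple Weil-Deligne representation corresponds to $\Pi_w|\cdot|^{1/2}$ (\cite[Theorem 2.1.1]{BLGGT}, \cite{Ca}).

In particular $\rho_\Pi$ is {\sl pure} at $w$, in the following sense. The space is the sum of the subspaces $B_j$, $j\in\Z$, on which the Frobenius eigenvalues have absolute value $q_w^{(j-1)/2}$, and the monodromy operator induces isomorphisms $N^j\colon B_j\to B_{-j}$ for $j\ge0$. For a pure $B$ one has $H^1(E_w,B)=0$ if $w\nmid p$, and $H^1_f(E_w,B)=H^1_g(E_w,B)$ if $w\mid p$. When $p$ splits completely in $E$, we identify the places above $p$ with the complex embeddings of $E$.

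\section{Central Zeros and Selmer Groups}\label{zeros}

\begin{thm}\label{selmer}
Suppose that $[F:\Q]$ is even, that $p$ splits completely in $E$, and that Leopoldt's conjecture holds for $F$ at $p$. Let $\Pi$ be a regular conjugate symplectic cuspidal representation of degree $n$, such that $\Pi_w$ is a sum of $n$ distinct characters for each $w\mid p$. If $\epsilon(\half,\Pi)=1$ and $L(\half,\Pi)=0$, then $H^1_f(E,\rho_\Pi)\neq0$.
\end{thm}

The proof occupies this section. Put $\rho=\rho_\Pi$ and $\mu=\mu_1^n$. At a given complex embedding, let $a_1>\cdots>a_k>0>a_{k+1}>\cdots>a_n$ be the weights of $\Pi$. Thus $k$ is the number of negative Hodge-Tate weights of $\rho$ there.

\subsection{A holomorphic cusp form}
For a lowest weight module of a real unitary group with lowest $K$-type $\Lambda$, define its {\sl ordered parameter} to be $\Lambda+\rho_c-\rho_{nc}$, with the weight of $\mu$ subtracted from every entry. Here $\rho_c$ and $\rho_{nc}$ are the half-sums of the compact and non-compact positive roots. For holomorphic discrete series the ordered parameter is decreasing.

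\begin{lem}\label{theta}
There are a skew-Hermitian space $W=W_0\oplus\mathbb H$, with $\dim W_0=n$ and $\mathbb H$ a hyperbolic plane, and a cuspidal representation $\tau$ of $\RU(W)(\A)$ with the following properties.
\begin{enumerate}
\item At each finite $v$, $\tau_v$ is the unique irreducible subrepresentation of the normalized induction of $\mu_v|\cdot|^{-1/2}\otimes\tau_{0,v}$ from the Levi subgroup $E_v^\times\times\RU(W_{0,v})$. Here $\tau_{0,v}$ has parameter $\Pi_v\otimes\mu_v$.
\item At each real $v$, $\tau_v$ is a lowest weight module of $\RU(k+1,n-k+1)$ with ordered parameter
\begin{equation}\label{ordered}
(a_1,\dots,a_k,-\half;\ \half,a_{k+1},\dots,a_n).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Since $[F:\Q]$ is even, there is a totally definite Hermitian space $V_0$ of dimension $n$ whose group is quasi-split at all finite places. By (C1), $\RU(V_0)$ has an automorphic representation $\pi_0$ with the simple parameter $\Pi\otimes\mu$. We take theta lifts with both splitting characters equal to $\mu$.

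At each place, $\pi_{0,v}$ has a non-zero lift to exactly one $n$-dimensional skew-Hermitian space $W_{0,v}$. The product of the sign invariants of $V_{0,v}$ and $W_{0,v}$ is the local root number of $\Pi$ (\cite{GI}, \cite{Pa}). Since $\epsilon(\half,\Pi)=1$, these spaces come from a global space $W_0$.

The function $L(s,\Pi)$ is entire and vanishes at $\half$. Hence the global lifts of $\pi_0$ to $W_0$ and to the smaller spaces of its Witt tower vanish (\cite[Theorem 2]{Yam}). By the tower property, the lift $\tau$ to $W$ is cuspidal.

The Rallis inner product formula (\cite[Section 11]{GQT}) expresses the inner product on $\tau$ as $L(\frac32,\Pi)\neq0$ times normalized local zeta integrals. These are non-zero because the local lifts are. This implication is \cite[Proposition 11.6]{GQT} at finite places, and follows from the compactness of $\RU(V_{0,v})$ at real places. Thus $\tau\ne0$. (For $n=1$ we are in the stable range.) Being cuspidal, $\tau$ is the tensor product of the local lifts.

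Part (1) is now \cite[Theorem 4.3]{AG} at non-split places and \cite{Mi} at split places. For (2), put $\alpha_i=a_i-k+i-\half$ for $i\le k$. By \cite{KV}, after removing the twist by $\mu$, the lowest $K$-type has highest weight $(\alpha_1,\dots,\alpha_k,0)+\frac n2$ on $\RU(k+1)$. The $i$-th entry of $\rho_c-\rho_{nc}$ is $k-i+\half-\frac n2$. Their sum is the first half of \eqref{ordered}, and the second half is symmetric.
\end{proof}

\subsection{A $p$-adic family}
Let $\CR$ be the Robba ring of $\Q_p$, with its usual element $t$. Let $D(\cdot)$ be the associated $(\varphi,\Gamma)$-module of a local Galois representation, and let $\CR(\delta)$ be the rank one module attached to a character $\delta$ of $\Q_p^\times$.

Let $w\mid p$. The characters $\nu_1,\dots,\nu_n$ of $\Pi_w$ decompose $D_{\rm dR}(\rho|_{G_{E_w}})$ into lines. Order them so that the first $k$ lines span a complement of $\mathrm{Fil}^0$, and use the dual order at $w^c$, where the same property then holds. These $k$ lines define a saturated submodule $D^+\subset D(\rho)$ whose Hodge-Tate weights are exactly the negative ones.

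By Lemma \ref{theta}(1), $\tau_w\otimes\mu_w^{-1}$ is the irreducible representation unitarily induced from $\nu_1,\dots,\nu_n$ and the trivial representation of $\GL_2$, taken in any order. It therefore embeds in the principal series of
$$(\nu_1,\dots,\nu_k,|\cdot|^{-1/2},|\cdot|^{1/2},\nu_{k+1},\dots,\nu_n).$$
To any ordered parameter $(a'_i)$ and any such sequence of characters $(\nu'_i)$, attach
\begin{equation}\label{delta}
\delta_{w,i}(y)=y^{a'_i+1/2}\,\nu'_i(y)\,|y|^{1/2},\qquad y\in\Q_p^\times .
\end{equation}
For $\tau$ this gives
\begin{equation}\label{atx}
\delta_{w,k+1}=1,\qquad\delta_{w,k+2}=\cyc,\qquad\CR(\delta_{w,1}\cdots\delta_{w,k})\cong\det D^+ .
\end{equation}

Let $S$ be a finite $c$-stable set of places $w\nmid p\infty$ of $E$, such that all data are unramified at the other such places. Take a tame level that is hyperspecial outside $S$, and at $S$ is small and has an Iwahori factorization. For $w\in S$, let $U_w$ be the Hecke operator of a uniformizer $\varpi_w$ in the factor $E_w^\times$ of the Levi subgroup in Lemma \ref{theta}(1). By Casselman's theory of canonical liftings, we can normalize $U_w$ so that its non-zero eigenvalues are the numbers
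\begin{equation}\label{Uw}
(\nu\mu_w^{-1}|\cdot|^{1/2})(\varpi_w),
\end{equation}
where $\nu$ is a character of $E_w^\times$ occurring at this level in the corresponding normalized Jacquet module. By Lemma \ref{theta}(1), $\tau$ contains a vector with $U_w=1$ for all $w\in S$. Let $\mathcal H$ be the commutative algebra generated by the $U_w$ and the spherical Hecke operators.

We apply \cite[Section 6]{BP} to the Shimura datum of $\RU(W)$, which is of abelian type. For overconvergent holomorphic cusp forms, the finite slope cohomology is concentrated in degree zero. Locally on weight space, the part of bounded slope is therefore a finite projective module that commutes with specialization. It carries the Hecke operators away from $p$. Classical cusp forms embed in its fibres at locally algebraic weights, and forms of small slope at dominant weights are classical. An irreducible component of the spectrum of the Hecke algebra through $\tau$ thus gives:
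\begin{itemize}
\item an integral affinoid $X$, a homomorphism $\mathcal H\to\CO(X)$, and continuous characters $\delta_{w,i}\colon\Q_p^\times\to\CO(X)^\times$;
\item a point $x\in X$ at which these specialize to the data of $\tau$;
\item a Zariski dense set $Z\subset X$ at which they specialize, by the same formula \eqref{delta}, to the data of cuspidal representations $\tau_z$ that are holomorphic discrete series at infinity.
\end{itemize}
We may require the gaps between the weights of each $\tau_z$ to exceed any given bound.

With large gaps, the parameter $\Psi_z$ of $\tau_z$ is generic and regular. So $\tau_z$ is tempered, and $\rho_z=\rho_{\Psi_z\otimes\mu^{-1}}$ is pure. The valuations of $\delta_{w,i}(p)$ are bounded on $X$. Hence the refinements at $z$ are numerically non-critical, and $D(\rho_z)$ is strictly trianguline with parameters $\delta_{w,i,z}$ (compare \cite[Section 2.4]{BC09}). As in \cite[Section 7.5]{BC09}, the traces of the $\rho_z$ are interpolated by a continuous pseudocharacter $T\colon G_E\to\CO(X)$. The spherical eigenvalues give
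$$T_x=\operatorname{tr}\rho+1+\cyc .$$

\subsection{A non-split extension}
Replace $X$ by a finite normal irreducible cover, $x$ by a preimage, and $Z$ by its inverse image. In this way we may assume that $T$ is the trace of a sum $\bigoplus_jR_j$ of absolutely irreducible representations over the fraction field of $\CO(X)$. We may also assume that any finitely many given characteristic polynomials split over $\CO(X)$. By normality each $R_j$ has traces in $\CO(X)$. The trivial character occurs once in $T_x$; say it occurs in the specialization of $R_1$.

We have $\dim R_1>1$. Otherwise $R_1$ is a character that is de Rham and pure at each $z\in Z$, so the Hodge-Tate-Sen weight of $R_1R_1^c$ is $-1$ on $Z$. It is then $-1$ on $X$, whereas it is $0$ at $x$.

Choose an element $e$ of the group algebra of $G_E$ that acts by $1$ on the trivial representation and by $0$ on the other constituents of $T_x$. It has an eigenvector in $R_1$ whose eigenvalue takes the value $1$ at $x$. This vector generates a finite $G_E$-stable $\CO(X)$-submodule of $R_1$. Choose such lattices arbitrarily in the other $R_j$.

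After a proper birational modification of $X$, the strict transforms of the lattices are vector bundles $\CV_j$ with continuous $G_E$-action (\cite[Sections 3.4 and 7.8]{BC09}). Put $\CV=\bigoplus\CV_j$. We keep the notation $X$, $x$, $Z$ after this and later modifications. Removing a proper closed subset from $Z$, we have $\CV_z\cong\rho_z$ for $z\in Z$.

The fibre $\CV_{1,x}$ is generated by a vector fixed by $e$, so its only irreducible quotient is trivial. Since its dimension exceeds one, $\CV_x$ has a quotient $Y$ that is a {\sl non-split} extension
\begin{equation}\label{ext}
0\longrightarrow B\longrightarrow Y\longrightarrow 1\longrightarrow0,
\end{equation}
where $B$ is $\cyc$ or an irreducible summand of $\rho$.

\subsection{Local properties of the extension}
\begin{lem}\label{atp}
Let $w\mid p$. If $B=\cyc$, then \eqref{ext} splits at $w$. If $B\subset\rho$, its class lies in $H^1_f(E_w,B)$.
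\end{lem}
\begin{proof}
We drop $w$ from the notation. Apply \cite[Corollary 6.3.10]{KPX} on the irreducible space $X$. After a further modification, $D(\CV)$ has a filtration with two properties near $x$. It is a triangulation with parameters $\delta_i$ outside a nowhere dense closed set, and its graded pieces become $\CR_X(\delta_i)[1/t]$ after inverting $t$. Step $k+1$ of the filtration gives an equivariant map
$$\CR_X(\delta_1\cdots\delta_{k+1})\longrightarrow\textstyle\bigwedge^{k+1}D(\CV)[1/t]$$
that is non-zero in every fibre. Its polar part along $t=0$ vanishes on a dense open set, hence everywhere, since $X$ is reduced.

Specializing at $x$ and using \eqref{atx}, we obtain a saturated submodule $D'\subset D(\CV_x)$ of rank $k+1$ and a non-zero map
\begin{equation}\label{det}
\det D^+\longrightarrow\det D'.
\end{equation}
The constituents of $D'[1/t]$ are those of $D^+[1/t]$, together with $\CR[1/t]$.

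Choose a Jordan-H\"older filtration of $\CV_x$ through the quotient $Y$, and intersect it with $D'$. The $n+2$ modules $\CR(\delta_{i,x})[1/t]$ are pairwise non-isomorphic. Hence the graded pieces of $D'$ are as follows: a submodule of full rank in $D^+\cap D(B')$ for each irreducible $B'\subset\rho$; a submodule $t^j\CR$ of $D(1)=\CR$; and zero in $D(\cyc)$.

It follows that $\det D'\cong t^{j'}\det D^+$ with $j'\ge j\ge0$. There is no non-zero map $\CR\to t^{j'}\CR$ for $j'>0$, so \eqref{det} forces $j=0$. Thus the image of $D'$ in $D(Y)$ maps onto $\CR$.

If $B=\cyc$, this image meets $D(B)$ trivially and splits the extension. Otherwise it meets $D(B)$ inside $D^+$, so the class of $Y$ comes from $H^1(D^+\cap D(B))$. An extension of $\CR$ by a de Rham module with negative Hodge-Tate weights is de Rham. The class therefore lies in $H^1_g=H^1_f$.
\end{proof}

\begin{lem}\label{awayp}
If $B=\cyc$, then $Y$ is unramified at every finite place $w\nmid p$.
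\end{lem}
\begin{proof}
For $w\notin S$ the whole family is unramified. Let $w\in S$, and suppose that $Y$ is ramified at $w$. Then $N\ne0$ on $Y$, so $Y$ is pure at $w$. The remaining constituents of $\CV_x$ are summands of $\rho$, so $\CV_x$ is pure at $w$.

Let $\Phi$ be a Frobenius lift corresponding to $\varpi_w$. Its eigenvalues on $\CV$ are global functions $g$. Define $j(g)$ by $|g(x)|=q_w^{(j(g)-1)/2}$. On a Zariski neighbourhood of $x$, grouping the generalized eigenspaces according to $j(g)$ gives a decomposition $\CV=\bigoplus_j\CV^{(j)}$. The monodromy operator of the family lowers $j$ by $2$.

The maps $N^j\colon\CV^{(j)}\to\CV^{(-j)}$ are isomorphisms at $x$, hence at some $z\in Z$. At that point the grading splits the monodromy filtration of $\rho_z$. Since $\rho_z$ is pure,
\begin{equation}\label{abs}
|g(z)|=|g(x)|\quad\text{for every eigenvalue $g$.}
\end{equation}

Let $u\in\CO(X)$ be the image of $U_w$, so that $u(x)=1$. At each point of $Z$ where $u\neq0$, its value has the form \eqref{Uw}. This is an eigenvalue of $\Phi$, because the local Langlands correspondence is compatible with cuspidal support (\cite{Moe}). By density and irreducibility, $u$ is one of the functions $g$. But $\tau_z$ is tempered, so Casselman's criterion gives $|\nu(\varpi_w)|\le1$ in \eqref{Uw}. Hence $|u(z)|\le q_w^{-1/2}$, which contradicts \eqref{abs}.
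\end{proof}

\begin{proof}[Proof of Theorem \ref{selmer}]
Suppose that $B=\cyc$. By Kummer theory and the two lemmas, \eqref{ext} is a non-zero element of $\CO_E^\times\otimes\overline\Q_p=\CO_F^\times\otimes\overline\Q_p$ that is trivial at all places above $p$. This contradicts Leopoldt's conjecture. Hence $B$ is a summand of $\rho$. By Lemma \ref{atp} and purity, \eqref{ext} is a non-zero class in $H^1_f(E,B)\subset H^1_f(E,\rho)$.
\end{proof}

\section{Simultaneous Non-vanishing of Central Values}\label{nonvan}

We prove Theorem \ref{main3}. Put $\rho_i=\rho_{\Pi_i}$. Twisting by an elementary character changes neither the weights nor the root number of $\Pi_i$.

\subsection{Auxiliary data}
\begin{lem}\label{cft}
Let $l$ be an odd prime. Let $S$ be a finite $c$-stable set of places of $E$ that contains the infinite places, those above $l$ and those ramified over $\Q$, and such that $\CO_{E,S}$ is principal. Let $\fq\notin S$ have degree one and split completely in
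$$K_{S,l}=E\big(\zeta_l,(\CO_{E,S}^\times)^{1/l}\big).$$
Then there is an elementary character of order $l$ that is trivial at $S$ and ramified exactly at $\fq$ and $\fq^c$.
\end{lem}
\begin{proof}
The $l$-th power residue symbol at $\fq$ is trivial on $\CO_{E,S}^\times$. It therefore defines a character $\chi_\fq$ of
$$\A_E^\times\Big/E^\times\prod_{w\in S}E_w^\times=\prod_{w\notin S}\CO_w^\times\Big/\CO_{E,S}^\times .$$
Take $\chi_\fq/\chi_\fq^c$.
\end{proof}

{\bf Quadratic characters.} Choose distinct rational primes $q_0,\dots,q_{r+1}$ that split completely in $E$, are prime to the levels, and are congruent to $1$ modulo $8\operatorname{disc}(E)$. The quadratic character $\omega_j$ of $E(\sqrt{q_j})/E$ is elementary.

{\bf Characters that change the sign.} For each $i$, Lemma \ref{glob} gives a character $\xi_i^0$ of $\A_E^\times/E^\times\A^\times$ that is trivial at all non-split places except one real place. There we choose it so that twisting changes the number of positive weights of $\Pi_i$ by exactly one. This is possible since the weights are distinct. Then $\epsilon(\half,\Pi_i\otimes\xi_i^0)=-1$.

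{\bf The prime $p$.} By regularity and Sen's theorem, the identity component of the monodromy group of $\bigoplus\rho_i$, at any one coefficient prime, contains an element with distinct eigenvalues. Let $E^0$ be the field cut out by the component group. The Frobenius eigenvalues have bounded degree over $\Q$. By Chebotarev's theorem, at a density one subset of the places split in $E^0$, no ratio of two of them is a root of unity. Fix one such place $u$, with eigenvalues $\alpha_1,\dots,\alpha_n$.

Let $L/\Q$ be a Galois number field containing $E^0$, the $\sqrt{q_j}$, the $\alpha_j$, all Frobenius traces of the $\rho_i$, and the values of the $\xi_i^0$ on finite ideles. Let $\Delta\subset L^\times$ be generated by $q_u$ and the $\alpha_j$. The ratios $\alpha_j/\alpha_{j'}$ have infinite order and absolute value one. So there is a homomorphism $\Delta\to\Z$ that kills $q_u$ and separates the $\alpha_j$.

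Choose an odd prime $l$ so large that they remain separated modulo $l$ and that $\Delta/\Delta^l$ injects into $L(\zeta_l)^\times/L(\zeta_l)^{\times l}$. By Kummer theory, there is a set of primes $p$ of positive density, split completely in $L(\zeta_l)$, such that this homomorphism modulo $l$ is the power residue symbol at a prime above $p$. We let $\mathbb C\cong\overline\Q_p$ induce that prime. After discarding a set of density zero, we fix $p$ with two further properties:
\begin{itemize}
\item each $\Pi_i$ is unramified above $p$, with distinct Satake parameters;
\item each reduction $\bar\rho_i$ is absolutely irreducible.
\end{itemize}
The second follows from (I) and \cite[Proposition 5.3.2]{BLGGT}. Each $\rho_i$ is defined over $\Q_p$, since its traces lie in $\Q_p$ and one element has distinct eigenvalues in $\Q_p$. By construction,
\begin{equation}\label{g0}
g_0=\mathrm{Frob}_u^{(p-1)/l}
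\end{equation}
fixes $\zeta_p$ and acts on $\bigoplus\bar\rho_i$ with distinct eigenvalues, all $l$-th roots of unity.

{\bf The modules.} By Lemma \ref{cft}, choose an elementary character $\theta$ of order $l$ that is trivial at all places used so far and ramified at a new pair $\fq_0,\fq_0^c$. Put $\CO=\Z_p[\zeta_p]$. Let $T_{ij}$ be an $\CO$-lattice in $\rho_i\otimes\theta\omega_j$, with reduction $M_{ij}$ over $\Fp$.

Divide $\xi_i^0$ by the Teichm\"uller lift of the reduction of its $p$-adic avatar. The result $\xi_i$ is trivial on $\A^\times$, agrees with $\xi_i^0$ at all non-split places, and has trivial reduction.

\subsection{Lowering Selmer ranks}
Let $T$ be a twist of some $T_{ij}$ by an algebraic character that is trivial on $\A^\times$ and has trivial reduction, and let $M$ be the reduction of $T$. At a finite place $w$, take the classes of $H^1(E_w,T)$ that lie in $H^1_f$ after inverting $p$, and let $\mathcal L_w(T)$ be their image in $H^1(E_w,M)$. These conditions define a subspace $\Sel(T)\subset H^1(E,M)$. We use the following standard properties.
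\begin{itemize}
\item If $\Sel(T)=0$, then $H^1_f(E,T[1/p])=0$.
\item $\mathcal L_w(T)$ and $\mathcal L_{w^c}(T)$ are orthogonal complements under $M^c\cong M^\vee(1)$.
\item $\mathcal L_w(T)$ is the unramified condition if $w\nmid p$ and $T$ is unramified at $w$.
\item $\dim\mathcal L_w(T)=\dim H^0(E_w,M)+k_w$. Here $k_w$ is the number of negative Hodge-Tate weights if $w\mid p$, and is zero otherwise.
\end{itemize}

\begin{lem}\label{flip}
The dimensions of $\Sel(T_{ij})$ and $\Sel(T_{ij}\otimes\xi_i)$ have opposite parity.
\end{lem}
\begin{proof}
By \cite{BC11}, $\Ind_E^FM_{ij}$ has a perfect alternating pairing with values in $\Fp(1)$. By Shapiro's lemma the two Selmer groups are defined by self-dual structures $\mathcal L$ and $\mathcal L'$ on it. By \cite[Theorem 1.4]{MR07}, their dimensions differ by $\sum_v\dim\mathcal L_v/(\mathcal L_v\cap\mathcal L'_v)$ modulo $2$. Non-split places contribute zero. At a split place, $\mathcal L_v=\mathcal L_w\oplus\mathcal L_w^\perp$, and the contribution is congruent to $\dim\mathcal L_w-\dim\mathcal L'_w$. This is $\pm1$ at exactly one place of $F$ above $p$, and zero elsewhere.
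\end{proof}

\begin{prop}\label{kill}
Fix $j\ne j'$. Let $T_1,\dots,T_s$ be twists as above whose reductions are distinct members of the list $M_{ij},M_{ij'}$ $(1\le i\le r)$. If every $\Sel(T_a)$ has even dimension, there is an elementary $\chi$ with $\chi^p=1$ such that $\Sel(T_a\otimes\chi)=0$ for all $a$.
\end{prop}
\begin{proof}
It suffices to lower one non-zero dimension by $2$ without changing the others. Say that $T=T_1$ has reduction $M=M_{ij}$, and that $x,y\in\Sel(T)$ are independent. Let $S$ be as in Lemma \ref{cft} for the prime $p$, and let it contain the ramification of all $T_a$. Let $K$ be the compositum of $K_{S,p}$ and the fields cut out by the modules of the list.

The $p$-th power of a suitable inertia element at $\fq_0$ is central in $\Gal(K/E)$. It acts on $M$ and $M^c$ by inverse scalars of odd order $l$. Hence $M\not\cong M^c$, and $H^1(\Gal(K/E),\cdot)$ vanishes for both modules. By absolute irreducibility,
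\begin{equation}\label{onto}
(x,y,x^c,y^c)\colon G_K\longrightarrow M^2\oplus(M^c)^2
\end{equation}
is surjective.

Multiply the element \eqref{g0} by inertia elements at $\fq_0$, $q_j$ and $q_{j'}$. We obtain an element $g$ such that $\theta(g)^{-1}$ is an eigenvalue of $\bar\rho_i(g_0)$, $\omega_j(g)=1$ and $\omega_{j'}(g)=-1$. Its fixed space is a line in $M$, hence also in $M^c$, and is zero in every other module of the list. Replacing $g$ by $g^p$ preserves this and makes $g$ trivial on $K_{S,p}$.

By \eqref{onto} and Chebotarev's theorem, there is a degree one place $\fq\notin S$ with Frobenius in $G_K\,g$ for which the localization map
\begin{equation}\label{loc}
\Sel(T)\longrightarrow H^1_{\rm ur}(E_\fq,M)\oplus H^1_{\rm ur}(E_{\fq^c},M)\cong\Fp^2
\end{equation}
is surjective. Let $\chi$ be the character of order $p$ given by Lemma \ref{cft}. Twisting by $\chi$ changes the local conditions only at $\fq$ and $\fq^c$. The other modules have no cohomology there, so their Selmer groups do not change.

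Let $z\in\Sel(T\otimes\chi)$. Pair $z$ with the conjugates of the elements of $\Sel(T)$. Global reciprocity and the surjectivity of \eqref{loc} show that $z$ is unramified at $\fq$ and $\fq^c$.

On the other hand, put $A=T\otimes\chi\otimes\Q_p/\Z_p$. Since $\zeta_p-1$ is a uniformizer of $\CO$, the inertia invariants of $A$ at $\fq$ are $A[\zeta_p-1]=M$. So $\mathcal L_\fq(T\otimes\chi)$ is the image of $H^0(E_\fq,M)$ under the connecting map for multiplication by $\zeta_p-1$ on $A$. The class of a vector $m$ restricts on inertia to
$$\gamma\longmapsto\frac{\chi(\gamma)-1}{\zeta_p-1}\,m,$$
so it is ramified unless $m=0$. The same holds at $\fq^c$. Thus $z$ vanishes at both places, and $\Sel(T\otimes\chi)$ is the kernel of \eqref{loc}.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
We first record how Theorem \ref{selmer} is used. Let $j\neq j'$, and let $\Pi'$ be $\Pi_i\otimes\theta\chi$ or $\Pi_i\otimes\xi_i\theta\chi$, with $\chi$ from Proposition \ref{kill}.
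\begin{itemize}
\item[$(*)$] If $\Pi'\otimes\omega_j$ and $\Pi'\otimes\omega_{j'}$ have the same root number, and $H^1_f$ vanishes for both, then both central values are non-zero.
\end{itemize}
To see this, let $F''=F(\sqrt{q_jq_{j'}})$. It has even degree, and $p$ splits completely in $EF''$. The base change of $\Pi'\otimes\omega_j$ to $EF''$ is cuspidal, because $\Pi_i$ is unramified at $q_j$. Its root number and $L$-function are the products of the two given ones, and its Selmer group is the sum of the two given ones. So $(*)$ follows from Theorem \ref{selmer} and (L).

We claim that for each $i$, at most one $\Sel(T_{ij})$ has odd dimension. Suppose that those for $j$ and $j'$ both do. By Lemma \ref{flip}, they become even after twisting by $\xi_i$. By Proposition \ref{kill}, both vanish after a further twist by some $\chi$. The two twisted representations have root number $-1$, so their central values vanish. This contradicts $(*)$.

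There are $r+2$ indices $j$. Hence there are two, $j$ and $j'$, for which $\Sel(T_{ij})$ and $\Sel(T_{ij'})$ have even dimension for all $i$. Proposition \ref{kill} gives a $\chi$ that makes these $2r$ groups vanish. All the root numbers are $1$, so $(*)$ gives $L(\half,\Pi_i\otimes\theta\chi\omega_j)\ne0$ for every $i$. The character $\theta\chi\omega_j$ is elementary.\qed

\section{Non-vanishing of Bessel and Fourier-Jacobi Periods}\label{periods}

Assume (L), and fix a finite place $v_0$ of $F$ that is inert in $E$. To obtain a class that is stable under descent, we relax the hypothesis at $v_0$. Call a cuspidal representation $\pi$ {\sl good} if:
\begin{itemize}
\item its parameter $\Pi$ is generic and satisfies (I);
\item it is a discrete series at the real places and is generic at the finite places $v\ne v_0$;
\item $\Pi_{v_0}$ has at most two distinct relevant summands, and they are characters.
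\end{itemize}

\subsection{Local root numbers}
In the next lemma, $\chi$ and the summands of $\Sigma_v$ are characters of $E_v^\times$ extending $\omega_{E/F,v}^n$.

\begin{lem}\label{local}
Let $\pi$ be good and let $v$ be non-split.
\begin{enumerate}
\item If $v$ is finite and $\chi$ is sufficiently ramified, the label $\alpha\mapsto\epsilon(\alpha\otimes\chi)$ is $1$ or $\bd$.
\item If $v=v_0$, every label has the form $\alpha\mapsto\epsilon(\alpha\otimes\chi)$.
\item If $v$ is real and $k\le\lambda_1(\pi_v)$, there is a sum $\Sigma_v$ of $n-k$ distinct characters such that $\alpha\mapsto\epsilon(\alpha\otimes\Sigma_v)$ is $\eta_{\pi_v}$ or $\eta_{\pi_v}\bd$. For $k=\lambda_1(\pi_v)$, the label $\beta\mapsto\epsilon(\Pi_v\otimes\beta)$ has sign sequence $s^\flat$, up to an overall sign and reversal.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $\alpha\otimes\chi=\alpha'\otimes\chi'$, with $\alpha'=\alpha\otimes\mu_{1,v}^{1-n}$ conjugate orthogonal. By \cite[Lemme 4.16]{De},
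$$\epsilon(\alpha'\otimes\chi')=\det\alpha'(y)^{-1}\,\epsilon(\chi')^{\dim\alpha},$$
where $\chi'(1+x)=\psi_v(xy)$ whenever the valuation of $x$ is at least half the conductor. Taking $x\in F_v$ shows that the image of $y$ in $E_v^\times/F_v^\times$ tends to $1$ as the conductor grows. Since $\det\alpha'$ is trivial on $F_v^\times$, the first factor is eventually $1$.

(2) At an inert place, a conjugate symplectic character of conductor $f$ has root number $(-1)^f$, up to a sign depending only on $\psi_v$ (\cite[Proposition 3.1]{GGP2}). Every $f\ge0$ occurs. This settles the case of one relevant character. If there are two, $\alpha_1$ and $\alpha_2$, let $f\ge1$ be the conductor of their ratio. The conductors of $(\alpha_1\chi,\alpha_2\chi)$ can be made equal to $(f+1,f+1)$, $(f+2,f+2)$, $(f-1,f)$ or $(f,f-1)$. These give all four pairs of signs.

(3) Let $i_1<i_2<\cdots$ be the indices $i$ with $s_i=s_{i+1}$; there are $n-\lambda_1(\pi_v)$ of them. Put $b_j=a_{i_j}-\half$. Add $\lambda_1(\pi_v)-k$ further distinct elements of $\frac n2+\Z$ below $a_n$, and let $\Sigma_v$ have weights $-b_j$. Up to a constant sign, the label at $a_i$ is $\prod_j\operatorname{sgn}(a_i-b_j)$. It changes between $i$ and $i+1$ exactly when $s_i=s_{i+1}$, as does $\eta_{\pi_v}$ by (C4).

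If no elements were added, the second label at $-b_j$ is $\pm(-1)^{i_j}$. By (C4), its signs $s'_j$ satisfy
$$s'_{j+1}/s'_j=(-1)^{i_{j+1}-i_j-1}=s_{i_{j+1}}/s_{i_j}.$$
Finally, $(s_{i_j})_j=s^\flat$.
\end{proof}

\subsection{The global descent step}
\begin{prop}\label{descent}
Let $\pi$ be good. Let $n=k+m$ with $k,m\ge1$ and $k\le\lambda_1(\pi_v)$ for all real $v$. There is a good $\sigma$ such that $(\pi,\sigma)$ has a non-zero period of type $[k\,1^m]$. Its parameter is automorphically induced from a Hecke character. Moreover:
\begin{enumerate}
\item if $k=\lambda_1(\pi_v)$, then $\lambda(\sigma_v)$ is $\lambda(\pi_v)$ with its first part removed;
\item if $\lambda(\sigma_v)=[m]$ for all real $v$, then $\sigma$ is globally generic.
\end{enumerate}
\end{prop}
\begin{proof}
Let $S$ be a finite set of non-split places that contains the real places and $v_0$. Take it so large that $E/F$, $\Pi$, $\mu_1$ and $\psi$ are unramified, and $\eta_{\pi_v}=1$, at the other non-split places. We choose sums $\Sigma_v$ of $m$ characters for $v\in S$, such that
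\begin{equation}\label{match}
\epsilon(\alpha\otimes\Sigma_v)=\eta_{\pi_v}(\alpha)\,\bd(\alpha)^{e_v},\qquad\sum_{v\in S}e_v\ \text{ even}.
\end{equation}
At real places we use Lemma \ref{local}(3). At finite $v\ne v_0$ we take $m$ copies of one character from Lemma \ref{local}(1). This determines the parity required of $e_{v_0}$. By Lemma \ref{local}(2), choose $\chi$ giving the required label at $v_0$ and $\chi'$ giving the trivial label. Put $\Sigma_{v_0}=\chi^{\oplus m}$ for odd $m$, and $\Sigma_{v_0}=\chi\oplus\chi'^{\,\oplus(m-1)}$ for even $m$.

Choose a rational prime $q\equiv1\pmod{2m}$ that is prime to the level, splits completely in $E$, and modulo which the primes below $S$ are non-zero $m$-th powers. Let $F'$ be the compositum of $F$ with the subfield of degree $m$ of $\Q(\zeta_q)$, and put $E'=EF'$. Then $F'$ is totally real and satisfies (L). The extension $F'/F$ is cyclic of degree $m$, split at $S$, totally ramified above $q$, and unramified elsewhere. Because of the total ramification, each base change $\Pi_{i,E'}$ is cuspidal and satisfies (I).

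If $m$ is even, also choose $v_1\notin S$, inert in both $E$ and $F'$, with residue cardinality $Q\ge3$. The place of $F'$ above $v_1$ splits in $E'$.

Multiply $\mu_1^n\circ N_{E'/E}$ by a character from Lemma \ref{glob} for $E'/F'$. We obtain a Hecke character $\chi_0$ of $E'$, extending $\omega_{E'/F'}^n$, with these properties:
\begin{itemize}
\item its components above $v\in S$ are the $m$ summands of $\Sigma_v$;
\item for even $m$, on the units at a place above $v_1$ it is a faithful character of $\mathbb F_{Q^m}^\times$;
\item it is unramified above the other non-split places of $F$.
\end{itemize}
These properties persist if $\chi_0$ is multiplied by an elementary character of $E'$, because a place of degree one lies above a split place of $F$.

Let $\Sigma$ be the automorphic induction of $\chi_0$ to $E$ (\cite{AC}). It is regular, hence cuspidal, and has sign $(-1)^n$. It satisfies (I), since the conjugates of $\chi_0$ are distinct. Its components at $S$ are the chosen ones. At $v_1$ it has the form $\beta\oplus\beta^{c\vee}$. The two summands have no inertial character in common, since $Q^m-1$ divides no $Q^j+1$ with $0<j<m$. So $\Sigma_{v_1}$ has no relevant summand.

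At every non-split $v\notin S$ we thus have $\epsilon(\alpha\otimes\Sigma_v)=1$. By \eqref{match} and (C1),
$$\epsilon(\half,\Pi_{i,E'}\otimes\chi_0)=\epsilon(\half,\Pi_i\times\Sigma)=\prod_v\eta_{\pi_v}(\Pi_{i,v})=1$$
for every $i$. Apply Theorem \ref{main3} over $E'/F'$. After multiplying $\chi_0$ by an elementary character, we have
$$L(\half,\Pi\times\Sigma)=\prod_iL(\half,\Pi_{i,E'}\otimes\chi_0)\ne0 .$$
Theorem \ref{ggp} gives a pair $(\pi',\sigma)$ with a non-zero period. By \eqref{match} and Lemma \ref{scale}, $\pi'$ is $\pi$ after rescaling the form.

At a finite non-split place $v\ne v_0$, the parameter $\Sigma_v$ has at most one distinct relevant summand, and it is a character. So $\eta_{\sigma_v}\in\{1,\bd\}$, and $\sigma_v$ is generic. At split places $\sigma_v$ is tempered, hence generic. Therefore $\sigma$ is good. Assertion (1) follows from Lemma \ref{local}(3), because $\lambda$ is unchanged by an overall sign and by reversal.

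For (2), we have $\eta_{\sigma_v}\in\{1,\bd\}$ for all $v\ne v_0$. If $m$ is odd, this also holds at $v_0$, and $\Sigma$ has odd degree. If $m$ is even, (C1) gives $\eta_{\sigma_{v_0}}(\chi)\,\eta_{\sigma_{v_0}}(\chi')^{m-1}=1$. Then again $\eta_{\sigma_{v_0}}\in\{1,\bd\}$, and $\Sigma_{v_1}$ has no relevant summand. In both cases Lemma \ref{scale} identifies $\sigma$ with the globally generic member in (C3).
\end{proof}

\section{On the Generic Summand Conjecture and the Wavefront Set}\label{final}

Let $\pi$ be as in Theorem \ref{main1}. Take for $v_0$ an inert place at which $\Pi$ is unramified. Then $\Pi_{v_0}$ has at most one distinct relevant summand, so $\pi$ is good.

\subsection{Proof of Theorem \ref{main1}}
If a Bessel module of index $\ell$ is non-zero, Lemma \ref{upper} gives $2\ell+1\le\lambda_1(\pi_v)$ for all real $v$. Conversely, assume these inequalities.

If $2\ell+1<n$, apply Proposition \ref{descent} with $k=2\ell+1$. It gives a Bessel module of index $\ell$ that pairs non-trivially with a cuspidal $\sigma$ of the required kind. The $L^2$-inner product with $\bar\sigma$ is then non-zero, and the parameter of $\bar\sigma$ is generic as well.

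If $2\ell+1=n$, then $\pi$ is generic at every place and some $\Pi_i$ has odd degree. By Lemma \ref{scale} and (C3), $\pi$ is globally generic. The stabilizer is the trivial group, and we take $\sigma$ trivial.

This proves the formula for $\ell_0(\pi)$. The case $\ell=\ell_0(\pi)$ is the Generic Summand Conjecture.\qed

\subsection{Proof of Theorem \ref{main2}}
We need the following lemma, which is proved in Appendix \ref{app}.

\begin{lem}\label{compose}
Suppose that $(\pi,\sigma)$ has a non-zero period of type $[k\,1^m]$ and that $\sigma$ has a generic parameter. If $\lambda'\in\fp(\sigma)$ has all parts at most $k$, then $[k,\lambda']\in\fp(\pi)$.
\end{lem}

We show by induction on the number of parts that $\lambda\in\fp(\pi)$ for every good $\pi$ with $\lambda(\pi_v)=\lambda\ne[n]$ at all real places. Write $\lambda=[k,\lambda']$. Proposition \ref{descent} gives a good $\sigma$, with $\lambda(\sigma_v)=\lambda'$ at all real places, that has a non-zero period with $\pi$. If $\lambda'$ has one part, then $\lambda'\in\fp(\sigma)$ by Proposition \ref{descent}(2). Otherwise this holds by induction. Lemma \ref{compose} now gives $\lambda\in\fp(\pi)$. By Lemma \ref{upper}, $\lambda$ dominates every element of $\fp(\pi)$.\qed

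\appendix
\section{Composition of Fourier Coefficients}\label{app}

We prove Lemma \ref{compose}. Its analogue for symplectic groups is due to Ginzburg, Rallis and Soudry (\cite{GRS03}). We organize the exchange of roots by deforming a grading, as in \cite{GGS}.

Write $V=V_k\oplus W$, and let $(e_1,h_1,f_1)$ be the triple in $\fu(V_k)$ that defines the period. The $L^2$-closure of the span of the functions \eqref{coef} is invariant and projects non-trivially to $\bar\sigma$. By multiplicity one it contains $\bar\sigma$. Choose a triple $(e_2,h_2,f_2)$ of type $\lambda'$ in $\fu(W)$ that supports a Fourier coefficient of $\bar\sigma$, and put $N'=\exp\fu(W)_{\ge2}$. Since $[N']$ is compact, the vanishing of this coefficient is a closed condition in $L^2$. Hence
\begin{equation}\label{comp}
\int_{[N']}\int_{[N_{\ge1}]}\varphi(un')\,\Theta(un')\,\psi_{f_2}^{-1}(n')\,du\,dn'\ne0
\end{equation}
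for some $\varphi\in\pi$ and some $\Theta$.

Decompose $\fg=\fu(V_k)\oplus\fu(W)\oplus M$. Let $M(a,b)$ be the part of $M$ of weights $(a,b)$ under $(h_1,h_2)$. Then $|a|\le k-1$, and also $|b|\le k-1$ by the hypothesis on $\lambda'$. For $0<t<1$ put
$$\fc_t=\fu(V_k)_{\ge2}\oplus\fu(W)_{\ge2}\oplus\bigoplus_{a+tb>1}M(a,b).$$
The bracket of two elements of the last summand lies in $\fu(V_k)_{>2}\oplus\fu(W)_{>2}$. So $\fc_t$ is a nilpotent subalgebra, and $f=f_1+f_2$ defines a character of $[\exp\fc_t]$. Let $\mathcal F_t$ be the corresponding Fourier coefficient.

{\bf Small $t$.} If $k$ is odd and $t$ is small, $\mathcal F_t$ is \eqref{comp}. Let $k$ be even. The space $Y=\bigoplus_{b>0}M(1,b)$ is isotropic in the symplectic space $\bigoplus_bM(1,b)$, and $\exp\fc_t=N_{\ge2}\exp(Y)N'$ for small $t$. The function $\Theta$ is the sum of the translates of its constant term $\Theta_Y$ along $Y$ by the rational points of $\bigoplus_{b<0}M(1,b)$. The group $N'$ acts unipotently on $Y$ and trivially on $Y^\perp/Y$. Hence $\Theta_Y$ is left invariant under $N'(\A)$ as well as under $\exp Y(\A)$. Unfolding the sum in \eqref{comp} exhibits $\mathcal F_t$ as an inner integral. In both cases $\mathcal F_t\neq0$ on $\pi$ for small $t$.

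{\bf Crossing a wall.} The algebra $\fc_t$ changes at finitely many values of $t$. At such a value, let $L^\pm$ be the sum of the $M(a,b)$ with $a+tb=1$ and $\pm b>0$. The algebra is $\fc_t\oplus L^-$ just before $t$ and $\fc_t\oplus L^+$ just after $t$. Both $L^+$ and $L^-$ normalize $\fc_t$ and its character, and their brackets lie in $\fc_t$.

Consider the pairing $\langle f,[x,y]\rangle$ on $L^+\times L^-$. Since $t<1$, only $f_1$ contributes, and it pairs $M(a,b)$ with $M(2-a,-b)$. On $L^-$ we have $a>1$, and on $L^+$ we have $a=1-tb>2-k$. In neither case is $a$ the lowest weight $1-k$. So $\operatorname{ad}f_1\colon M(a,b)\to M(a-2,b)$ is bijective, and the pairing is perfect. By the exchange of roots (\cite[Section 7.1]{GRS11}), the coefficient before $t$ is non-zero on $\pi$ if and only if the coefficient after $t$ is.

Thus $\mathcal F_t\neq0$ on $\pi$ for $t$ close to $1$. For such $t$, the algebra $\fc_t$ contains the part of $\fg$ of degree at least $2$ under $h_1+h_2$. The Fourier coefficient attached to $f$, which has type $[k,\lambda']$, is then an inner integral of $\mathcal F_t$, and so it is non-zero on $\pi$.\qed

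\begin{thebibliography}{JLLMZ}
\bibitem[AC]{AC} J. Arthur and L. Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.
\bibitem[AG]{AG} H. Atobe and W. T. Gan, {\it Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. 210 (2017).
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, {\it Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BC09]{BC09} J. Bella\"iche and G. Chenevier, {\it Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BC11]{BC11} J. Bella\"iche and G. Chenevier, {\it The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem[Be]{Be} R. Beuzart-Plessis, {\it Endoscopie et conjecture locale raffin\'ee de Gan-Gross-Prasad pour les groupes unitaires}, Compos. Math. 151 (2015); {\it A local trace formula for the Gan-Gross-Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque 418 (2020).
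\bibitem[BPC]{BPC} R. Beuzart-Plessis and P.-H. Chaudouard, {\it The global Gan-Gross-Prasad conjecture for unitary groups. II. From Eisenstein series to Bessel periods}, arXiv:2302.12331.
\bibitem[BLX]{BLX} P. Boisseau, W. Lu and H. Xue, {\it The global Gan-Gross-Prasad conjecture for Fourier-Jacobi periods on unitary groups III}, arXiv:2601.01738.
\bibitem[BP]{BP} G. Boxer and V. Pilloni, {\it Higher Coleman theory}, arXiv:2110.10251.
\bibitem[Br]{Br} A. Brumer, {\it On the units of algebraic number fields}, Mathematika 14 (1967).
\bibitem[Ca]{Ca} A. Caraiani, {\it Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); {\it Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[De]{De} P. Deligne, {\it Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349, 1973.
\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, {\it Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).
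\bibitem[GGP2]{GGP2} W. T. Gan, B. Gross and D. Prasad, {\it Restrictions of representations of classical groups: examples}, Ast\'erisque 346 (2012).
\bibitem[GI]{GI} W. T. Gan and A. Ichino, {\it The Gross-Prasad conjecture and local theta correspondence}, Invent. Math. 206 (2016).
\bibitem[GQT]{GQT} W. T. Gan, Y. Qiu and S. Takeda, {\it The regularized Siegel-Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).
\bibitem[GRS03]{GRS03} D. Ginzburg, S. Rallis and D. Soudry, {\it On Fourier coefficients of automorphic forms of symplectic groups}, Manuscripta Math. 111 (2003).
\bibitem[GRS11]{GRS11} D. Ginzburg, S. Rallis and D. Soudry, {\it The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[GGS]{GGS} R. Gomez, D. Gourevitch and S. Sahi, {\it Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).
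\bibitem[He]{He} V. Hernandez, {\it Families of Picard modular forms and an application to the Bloch-Kato conjecture}, Compos. Math. 155 (2019).
\bibitem[JLLMZ]{JLLMZ} D. Jiang, D. Liu, Z. Luo, J.-J. Ma and L. Zhang, {\it Arithmetic wavefront set and microlocal structure of Harish-Chandra character}, arXiv:2606.05735.
\bibitem[JLZ]{JLZ} D. Jiang, D. Liu and L. Zhang, {\it Arithmetic wavefront sets and generic $L$-packets}, arXiv preprint, 2022.
\bibitem[JZ]{JZ} D. Jiang and L. Zhang, {\it Arthur parameters and cuspidal automorphic modules of classical groups}, Ann. of Math. 191 (2020); arXiv:1508.03205.
\bibitem[JZ2]{JZ2} D. Jiang and L. Zhang, {\it On the non-vanishing of the central value of certain $L$-functions: unitary groups}, arXiv:1806.04340.
\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin and P.-J. White, {\it Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
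\bibitem[KV]{KV} M. Kashiwara and M. Vergne, {\it On the Segal-Shale-Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).
\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, {\it Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Ma]{Ma} H. Matumoto, {\it Whittaker vectors and associated varieties}, Invent. Math. 89 (1987).
\bibitem[MR07]{MR07} B. Mazur and K. Rubin, {\it Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. 166 (2007).
\bibitem[MR18]{MR18} B. Mazur and K. Rubin, {\it Diophantine stability}, Amer. J. Math. 140 (2018).
\bibitem[Mi]{Mi} A. M\'inguez, {\it Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[Moe]{Moe} C. M\oe glin, {\it Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. 233 (2007).
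\bibitem[Mok]{Mok} C. P. Mok, {\it Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[Pa]{Pa} A. Paul, {\it Howe correspondence for real unitary groups}, J. Funct. Anal. 159 (1998).
\bibitem[SU]{SU} C. Skinner and E. Urban, {\it Vanishing of $L$-functions and ranks of Selmer groups}, Proc. ICM 2006, Vol. II.
\bibitem[TY]{TY} R. Taylor and T. Yoshida, {\it Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).
\bibitem[Tr]{Tr} P. Trapa, {\it Annihilators and associated varieties of $A_{\mathfrak q}(\lambda)$ modules for $U(p,q)$}, Compos. Math. 129 (2001).
\bibitem[Xue]{Xue} H. Xue, {\it Bessel models for real unitary groups: the tempered case}, Duke Math. J. 172 (2023); {\it Fourier-Jacobi models for real unitary groups}, J. Funct. Anal. 287 (2024).
\bibitem[Ya]{Ya} A. Yamamoto, {\it Orbits in the flag variety and images of the moment map for classical groups I}, Represent. Theory 1 (1997).
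\bibitem[Yam]{Yam} S. Yamana, {\it $L$-functions and theta correspondence for classical groups}, Invent. Math. 196 (2014).
\end{thebibliography}
\end{document}
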